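# The topological string/spectral theory correspondence for local P¹×P¹

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Grassi–Hatsuda–Mariño formula for the spectral determinant of the quantized mirror curve of local P¹×P¹, for every ħ > 0 and every positive mass. We also prove that the topological string side converges. The resolvent is built by modifying a diagonal q-connection along geometric progressions, following Knizel's treatment of the q-Hahn gap probability.

## 1. The result

For $\hbar,m>0$ define
$$\mathsf O=e^{\mathsf x}+me^{-\mathsf x}+e^{\mathsf p}+e^{-\mathsf p},\qquad[\mathsf x,\mathsf p]=i\hbar,$$
on $L^2(\mathbb R)$ as a sum of quadratic forms. Its inverse is trace class [KM, LST], so $\Xi(\kappa)=\det(1+\kappa\mathsf O^{-1})$ is entire.

The refined topological string on local P¹×P¹ is given by Nekrasov's sum over pairs of partitions:
$$Z(q_1,q_2;Q_1,m)=\sum_{\lambda_+,\lambda_-}\frac{(q_1q_2m)^{|\lambda_+|+|\lambda_-|}}{\prod_{\sigma,\sigma'=\pm}N_{\lambda_\sigma\lambda_{\sigma'}}\big(Q_1^{(\sigma-\sigma')/2}\big)},$$
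$$N_{\lambda\mu}(u)=\prod_{s\in\lambda}\big(1-uq_1^{-l_\mu(s)}q_2^{a_\lambda(s)+1}\big)\prod_{s\in\mu}\big(1-uq_1^{l_\lambda(s)+1}q_2^{-a_\mu(s)}\big).$$
Here $a_\lambda,l_\lambda$ are arm and leg lengths. The free energy is the power series in $Q_1$ and $Q_2=mQ_1$
$$\mathcal F(q_1,q_2;Q)=\log Z-\sum_{w\ge1}\frac{(1+q_1^wq_2^w)\,Q_1^w}{w(1-q_1^w)(1-q_2^w)}.\tag{1}$$

Put $\ell=\log m$, $\kappa=e^\mu$, $q=e^{i\hbar}$ and $\tilde q=e^{4\pi^2i/\hbar}$. The quantum mirror map [ACDKV] is
$$t(\mu)=2\oint_{|z|=1}\log Y(z)\frac{dz}{2\pi iz}=2\mu-2(1+m)\kappa^{-2}+\cdots,\tag{2}$$
where $Y\approx\kappa$ is the continued fraction solving $Y(z)+m/Y(qz)=z+z^{-1}+\kappa$. Set $Q=(e^{-t},e^{\ell-t})$, $\tilde Q_i=Q_i^{2\pi/\hbar}$, $\tilde m=m^{2\pi/\hbar}$, and
$$F^{NS}=-i\lim_{q_2\to1}(1-q_2)\mathcal F(q,q_2;Q),\qquad\mathcal E=t\partial_t+\ell\partial_\ell+\hbar\partial_\hbar .$$
The grand potential of [GHM] is
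$$J=\frac{t^3}{12\pi\hbar}-\frac{\ell t^2}{8\pi\hbar}+\Big(\frac{\pi}{6\hbar}-\frac{\hbar}{24\pi}\Big)t+\frac{\mathcal E-1}{2\pi}F^{NS}+\mathcal F(\tilde q,\tilde q^{-1};\tilde Q),\tag{3}$$
evaluated at $t=t(\mu)$. The last two terms have poles at rational $\hbar/\pi$, which cancel when the terms are grouped by curve class (§2).

**Theorem.** *For all $\hbar,m>0$ there are constants $\mu_0$ and $A$ such that, for $\operatorname{Re}\mu>\mu_0$, the series $J$ converges and*
$$\det(1+e^\mu\mathsf O^{-1})=e^{A}\sum_{N\in\mathbb Z}e^{J(\mu+2\pi iN)}.\tag{4}$$

This is the conjecture of [GHM] for local P¹×P¹. The constant $A(\hbar,m)$ is fixed by $\Xi(0)=1$ (see §8). We do not evaluate it in closed form. Section 8 extends (4) to complex masses, including the ABJM matrix model, where it was conjectured in [HMMO].

**Previous results.** The trace class property and the Weyl law are proved in [KM, LST], and the kernel of $\mathsf O^{-1}$ is computed in [KMZ]. Bonelli, Grassi and Tanzini established (4) in a four-dimensional scaling limit $\hbar\to\infty$ [BGT1]. They also related its right side to q-Painlevé III₃ [BGT2]. Gavrylenko [G] expressed q-Painlevé Nekrasov sums as Fredholm determinants of a different operator. Consequences of the conjecture at $\hbar=2\pi$ are studied in [DKS], and related quantization conditions are derived conditionally in [BGR]. To my knowledge, (4) had not been proved for any finite $\hbar$.

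**Method.** Knizel [K], following Arinkin and Borodin [AB], modifies a bundle with a diagonal q-connection by residue conditions along a geometric progression. She identifies the resulting τ-function with a Fredholm determinant. Here the two Floquet solutions of $\mathsf O+\kappa$ carry a diagonal $\tilde q$-connection, and removing their poles is a modification of the same kind. It produces the resolvent, and its τ-function produces the sum over $N$.

## 2. Convergence of the right side

**Lemma 1.** *There are symmetric Laurent polynomials $f_d$, with exponents $O(|d|^2)$, such that*
$$\mathcal F=\sum_{0\ne d\in\mathbb Z_{\ge0}^2}\sum_{w\ge1}\frac{f_d(q_1^w,q_2^w)\,Q^{wd}}{w(1-q_1^w)(1-q_2^w)}.$$

*Proof.* We have $Z=\sum(q_1q_2m)^n\chi(M(2,n),\mathcal O)$, where $M(2,n)$ is the moduli space of framed sheaves [NY]. Localize with respect to the framing torus. The fixed locus is a union of products of two Hilbert schemes of $\mathbb C^2$. Its normal bundle has two weight spaces $\mathcal N_\pm$, each of rank $n$ and additive over disjoint supports. Hence the pushforwards to $S^n\mathbb C^2$ of the graded sheaves $\mathrm{Sym}(\mathcal N_+^\vee\oplus\mathcal N_-)\otimes\det\mathcal N_-[n]$ form a factorizable sequence.

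By [O, Lemma 5.3.4], the Euler characteristics of such a sequence sum to the plethystic exponential of Euler characteristics of classes on $\mathbb C^2$. This is the stated form. Symmetry follows by transposing partitions.

Each term of the $Q^d$ coefficient of $Z$ is a monomial of degree $O(|d|^2)$ divided by $2d_2$ binomials of degree $O(|d|)$. Its pole order at $q_i=0,\infty$ is therefore at most $C|d|^2$. This bound survives the plethystic logarithm because $|d|^2$ is superadditive. ∎

**Proposition 2.** *The absolute values of the coefficients of $f_d$ sum to at most $C^{|d|}$.*

*Proof.* For $R\in\mathbb Z^2$ write $q^RQ=(q^{R_1}Q_1,q^{R_2}Q_2)$ and
$$G_R=\mathcal F(q_1,q_2/q_1;q_1^RQ)+\mathcal F(q_1/q_2,q_2;q_2^RQ)-\mathcal F(q_1,q_2;Q).$$
Let $\mathcal R=\{(0,0),(\pm1,0),(0,\pm1)\}$. The five rank-two blowup equations of [NY, (2.2) and Theorem 2.4] with nonzero right side state that, for $R\in\mathcal R$,
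$$\sum_{n\in\mathbb Z}\epsilon_{R,n}\,Q_1^{n^2+nR_2}Q_2^{n^2+nR_1}\exp G_{R+(2n,2n)}=1.\tag{5}$$
Here $\epsilon_{R,n}$ is a signed monomial in $q_1,q_2$, and $\epsilon_{R,0}=1$. The factors $l^{\vec k}_\alpha$ of [NY] are supplied, up to monomials, by the second term of (1).

Take generic $(q_1,q_2)$ on the unit torus $\mathbb T^2$. The $Q^d$ coefficient of $G_R$ has the form $G_{R,d}=\sum_{i=1}^3c_i\xi_i^R$ with $\xi_i\in\mathbb T^2$. We claim that, with an absolute constant,
$$|G_{R+(n,n),d}|\le C(1+n^2)\max_{R'\in\mathcal R}|G_{R',d}|\qquad(R\in\mathcal R).\tag{6}$$

The surface $\{xx'=yy'=1\}\subset\mathbb C^4$ is cut out by quadrics and contains no line. So none of its length-three subschemes is collinear, and $1,x^{\pm1},y^{\pm1}$ span the functions on each of them. The subschemes supported on $\mathbb T^2$ form a compact subset of the Hilbert scheme. Thus a fixed monomial can be interpolated at any three points of $\mathbb T^2$ by these five functions, with bounded coefficients. This proves (6) for $n=0,1,2$. Newton interpolation of $\zeta^n$ at three unimodular nodes has coefficients $O(n^2)$, which gives all $n$.

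Put $\|G\|_D=\sum_{|d|\le D}r^{|d|}\max_{\mathcal R}|G_{R,d}|$. By (5) and (6),
$$\|G\|_{D+1}\le-5\log\Big(1-\sum_{n\ne0}r^{n^2}e^{Cn^2\|G\|_D}\Big).$$
For a small absolute $r$, induction gives $\|G\|_D\le1$ for all $D$.

With $\xi=q_1^{d_2}$ and $\xi'=q_2^{d_2}$, the coefficient $\mathcal F_d$ satisfies
$$G_{(0,1),d}-(\xi+\xi')G_{(0,0),d}+\xi\xi'G_{(0,-1),d}=-(1-\xi)(1-\xi')\mathcal F_d.$$
By Möbius inversion, $|(1-\xi)(1-\xi')f_d|\le16|d|r^{-|d|}$ on $\mathbb T^2$. The same bound then holds for the coefficients of this Laurent polynomial. Dividing by the two binomials takes partial sums, which costs a polynomial factor by Lemma 1. The case $d_2=0$ is explicit in (1). ∎

Now let $n_d=f_d(1,1)$ and write
$$\frac{f_d(q,q^{-1})}{(1-q)(1-q^{-1})}=\frac{n_d}{(1-q)(1-q^{-1})}+\alpha_d(q),\qquad\frac{f_d(q,1)}{1-q}=\frac{n_d}2\,\frac{1+q}{1-q}+\beta_d(q).$$
The Laurent polynomials $\alpha_d,\beta_d$ obey bounds of the same type as $f_d$. Their contribution to (3) converges absolutely for large $\operatorname{Re}t$.

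The coefficient of $n_d$ in (3) is the residue expansion of
$$\mathcal I(T)=\frac1{8i}\oint\frac{e^{-sT}\cot(\hbar s/2)}{s\sin^2\pi s}\,ds,\qquad T=d_1t+d_2(t-\ell),$$
where the contour encircles the positive poles counterclockwise. The poles $s=w$ give the $F^{NS}$ terms, and the poles $s=2\pi w/\hbar$ give the others. The integral is continuous in $\hbar>0$, and it is the meaning of these grouped terms for every $\hbar$.

Place the contour at distance $1/(1+|T|)$ from the real axis. This gives $|\mathcal I(T)|\le C(1+|T|)^2e^{-c\operatorname{Re}T}$. Hence, for large $\operatorname{Re}t$,
$$J=(\text{the cubic in (3)})+O\big(|t|^2e^{-c\operatorname{Re}t}\big),\tag{7}$$
locally uniformly in $\hbar>0$ and $\ell\in\mathbb C$.

Since $t(\mu+2\pi i)=t(\mu)+4\pi i$, the series $\Sigma(\mu)=\sum_Ne^{J(\mu+2\pi iN)}$ has Gaussian decay in $N$. It is holomorphic in $(\mu,\ell)$ and continuous in $\hbar$. It is not identically zero, since the term $N=0$ dominates as $t-\ell/2\to+\infty$.

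## 3. Formal solutions

Put $a=t/2$, $P(z)=z+z^{-1}+2\cosh a$, and $z_{\sigma j}=-e^{\sigma a}q^{-j}$ for $\sigma=\pm$. Let $\mathcal W=\lim_{q_2\to1}(1-q_2)\log Z(q,q_2)$, so that
$$F^{NS}=-i\mathcal W-\sum_w\cot(w\hbar/2)\,Q_1^w/w^2.$$
The next proposition uses the cluster expansion of [NS, MY] and the Wronskian method of [KT].

**Proposition 3.** *There is a formal series in $m$, with coefficients rational in $z,q,e^a$,*
$$\nu(z)=1+\sum_{\sigma,\,j\ge1}r_{\sigma j}\frac z{z-z_{\sigma j}},\tag{8}$$
*such that, for some $c_0$ and $\kappa$ independent of $z$,*
$$\nu(z)\nu(1/qz)-\frac{m\,\nu(qz)\nu(1/z)}{P(z)P(qz)}=c_0,\tag{9}$$
$$P(z)\nu(z/q)+\frac{m\,\nu(qz)}{P(qz)}=(z+z^{-1}+\kappa)\,\nu(z).\tag{10}$$
*Moreover $s:=\nu(z_{+0})/\nu(z_{-0})=\exp\partial_t\mathcal W$, and*
$$r_{\sigma j}=\frac{s^\sigma m^j\,\nu(1/z_{\sigma j})}{(z_{\sigma0}-z_{\sigma0}^{-1})\,P(z_{\sigma j})\prod_{l=1}^{j-1}P(z_{\sigma l})^2}.\tag{11}$$

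*Proof.* All claims are coefficientwise rational identities, so take $q,q_2\in(0,1)$ and $a$ near the imaginary axis. By the integral formula proved in [FM], with all variables on $|z|=q^{-1/2}$,
$$Z=\sum_n\frac1{n!}\oint\prod_{j=1}^n\frac{dz_j}{2\pi iz_j}\frac{(1-qq_2)\,m}{(1-q)(1-q_2)P(z_j)P(qq_2z_j)}\prod_{j\ne k}\frac{(z_j-z_k)(z_j-qq_2z_k)}{(z_j-qz_k)(z_j-q_2z_k)}.$$
Put $\varepsilon=1-q_2$, $U(z)=m/(P(z)P(qz))$ and $K(z)=\sum_{n\in\mathbb Z}q^{|n|}z^n$. By Cauchy's determinant, the integrand is
$$\det\Big(\frac{z_j}{z_j-q_2z_k}\Big)\prod_j\big(U(z_j)+O(\varepsilon)\big)\prod_{j<k}\big(1+\varepsilon K(z_j/z_k)+O(\varepsilon^2)\big).$$
Expand the determinant into cycles and the last product into graphs. Then $\log Z$ is the sum of the connected terms.

An $l$-cycle integrates a monomial of nonzero total degree to $0$. It integrates one of degree zero to $q_2^p/(1-q_2^l)$ for some $p\ge0$. So $\varepsilon$ times the cycle is uniformly bounded on absolutely convergent Fourier series, and tends to $1/l$ times integration over the diagonal.

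Each cycle costs $\varepsilon^{-1}$ and each edge gains $\varepsilon$, so only trees of cycles survive in $\mathcal W$. Their vertices have weight $(-1)^{l-1}U^l/l^2$ and their edges have weight $ll'K$. Rooting the trees gives
$$\partial_a\mathcal W=\oint\varrho\,\partial_a\log U\,\frac{dz}{2\pi iz},\qquad\varrho=\log\big(1+Ue^{K*\varrho}\big).\tag{12}$$

Both $U$ and $\varrho$ are invariant under $z\mapsto1/qz$. So we can write $\varrho=-\log c_0+\log\nu(z)+\log\nu(1/qz)$, where $\log\nu$ is the part with positive powers of $z$. The second equation of (12) is then (9). Inductively, the coefficients of $\nu$ are rational and bounded at infinity, with poles only at the $z_{\sigma j}$, $j\ge1$.

Next,
$$\partial_a\log U=\sum_\sigma\sigma\sum_{n\ge1}\big[(z_{\sigma0}/z)^n-(qz/z_{\sigma0})^n\big],$$
so the first equation of (12) gives $\partial_a\mathcal W=2\log s$. Examining (9) at $z_{\sigma1},z_{\sigma2},\dots$ in turn shows that the poles are simple and gives (11).

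Finally, let $h(z)$ be the left side of (10) divided by $\nu(z)$. Comparing (9) at $z$ and $z/q$ gives $h(z)=h(1/z)$. The possible poles $z_{\sigma j}$, $j\ge1$, of $h$ are disjoint from their inverses, so $h$ has no poles in $\mathbb C^*$. As $h\sim1/z$ at $0$, (10) follows. ∎

## 4. Floquet solutions

In §§4–7 assume that $\hbar/\pi$ is Diophantine and that $a$ is real and large. Then $|1-q^j|^{-1}$ and $|1-\tilde q^j|^{-1}$ are $O(j^D)$ for some $D$. Euler's identity
$$\sum_j\frac{z^j}{(q;q)_j}=\exp\sum_j\frac{z^j}{j(1-q^j)}$$
gives $|(q;q)_j|\ge c^j$, and likewise for $\tilde q$.

Equations (8) and (11) form a closed system for $y_{\sigma j}=\nu(1/z_{\sigma j})$, $j\ge0$, with $s=y_{-0}/y_{+0}$. The explicit factor in (11) is bounded by $(C|Q_2|)^j$. For small complex $Q_1,Q_2$, the system is a contraction near $y=1$ in the norm $\sup(1+j)^{-D}|y_{\sigma j}|$. Therefore the $r_{\sigma j}$ are holomorphic in $Q$, and $|r_{\sigma j}|\le(C|Q_2|)^j$.

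By (10), $Y=P(z)\nu(z/q)/\nu(z)$ is the continued fraction in (2). The mean of $\log Y$ on the unit circle is $a$. So $\kappa$ and $t=2a$ are related by the mirror map, and $\kappa$ is real and large.

**Functions with dense poles.** For $\alpha=(\sigma,n)\in I=\{\pm\}\times\mathbb Z_{\ge0}$ put $x_\alpha=\sigma a+i\pi(2n+1)$. Call $x_\alpha+i\hbar\mathbb Z$ a *string*, and let $\Pi$ be the union of the strings. Give the points $\pm(x_\alpha+ij\hbar)$ height $1+n+|j|$.

A *Borel function* is, on each horizontal strip of finite width, a holomorphic function plus a sum of principal parts at points of $\pm\Pi$. The pole orders must be bounded, and the coefficients must decay faster than any power of the height.

The distances between these points, and from them to the lines $\operatorname{Im}x\in\hbar\mathbb Z$, are bounded below by inverse powers of the heights. This has three consequences.

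- Borel series converge with all derivatives on those lines and on almost every horizontal line.
- They form a differential algebra (multiply using partial fractions), with compatible Laurent expansions at each pole.
- The residue theorem holds term by term.

The series below can also be differentiated termwise in $a$.

**The solutions.** Let $S$ be the hyperbolic gamma function with periods $2\pi,\hbar$ [R]. Put $\eta=\pi+\hbar/2$ and $\vartheta_w=2\pi^2w/\hbar$. The zeros of $S$ are $i\eta+2\pi i\mathbb Z_{\ge0}+i\hbar\mathbb Z_{\ge0}$, and
$$S(x)S(-x)=1,\qquad\frac{S(x+i\hbar/2)}{S(x-i\hbar/2)}=2\cosh\frac x2,\qquad\frac{S(x+i\pi)}{S(x-i\pi)}=2\cosh\frac{\pi x}\hbar .$$
For $\operatorname{Re}x>0$, summing residues in its integral representation gives
$$\log S(x)=-i\Big(\frac{x^2}{4\hbar}+\frac{\pi^2}{12\hbar}+\frac\hbar{48}\Big)+\sum_w\frac{(-1)^w}{2iw}\Big(\frac{e^{-wx}}{\sin(w\hbar/2)}+\frac{e^{-2\pi wx/\hbar}}{\sin\vartheta_w}\Big).\tag{13}$$
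Differentiating the integral first shows that (13) may be differentiated termwise in $\hbar$.

Write $\Lambda=\sqrt m$, $\langle x\rangle=2\sinh(\pi x/\hbar)$, and $P(x)$ for $P(e^x)$. Define
$$\gamma(x)=\frac{\Lambda^{x/i\hbar}}{S(x+i\hbar/2-a)\,S(x+i\hbar/2+a)},\qquad\psi_\pm(x)=c_0^{-1/2}\gamma(\pm x)\,\nu(e^{\pm x}).$$
The functional equations of $S$ give
$$\frac{\gamma(x)}{\gamma(x-i\hbar)}=\frac\Lambda{P(x)},\qquad\gamma(x)\gamma(-x)=\frac1{P(x)},\qquad\frac{\gamma(x+i\pi)}{\gamma(x-i\pi)}=\frac{-\tilde m^{1/2}}{\langle x-a\rangle\langle x+a\rangle}.\tag{14}$$
The last relation is the diagonal $\tilde q$-connection, in the coordinate $e^{2\pi x/\hbar}$.

Put $[\phi,\chi](x)=\Lambda\big(\phi(x-i\hbar)\chi(x)-\phi(x)\chi(x-i\hbar)\big)$. By (9) and (10), the Borel functions $\psi_\pm$ satisfy
$$\Lambda\big(\psi(x+i\hbar)+\psi(x-i\hbar)\big)=(2\cosh x+\kappa)\psi(x),\qquad[\psi_+,\psi_-]=1.\tag{15}$$
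By (13), at both ends of a horizontal strip,
$$|\psi_\pm(x)|\le Ce^{-(1/2\pm\operatorname{Im}x/\hbar)|\operatorname{Re}x|}.\tag{16}$$
Derivatives cost only polynomial factors.

The zeros of $\gamma$ cancel the poles of $\nu(e^x)$ in $-\Pi$. So $\psi_\pm$ has only simple poles, and they lie in $\pm\Pi$. Along a string, $\operatorname{Res}\psi_+$ and $\psi_-$ solve the same three-term recurrence, and their Casoratian vanishes by (15). Since $\psi_-(x_\alpha)\neq0$,
$$\operatorname{Res}_p\psi_+=\omega_\alpha\psi_-(p)\qquad(p\in x_\alpha+i\hbar\mathbb Z).\tag{17}$$

Taking $p=x_\alpha$ gives $\omega_\alpha=s^\sigma\operatorname{Res}_{x_\alpha}P\gamma^2$. We have $S(x+i\eta)/S(x-i\eta)=2\sinh(x/2)\langle x\rangle$, and hence $S'(i\eta)^2=-2\pi/\hbar$. With (14) this yields
$$\omega_{\sigma n}=\frac\hbar{2\pi}\,\frac{\tilde m^{n+1/2}\,e^{i\sigma\Theta}}{\langle\sigma t\rangle\prod_{l=1}^n\langle2\pi il\rangle^2\langle\sigma t+2\pi il\rangle^2},\qquad e^{i\Theta}=\frac{s\,\Lambda^{t/i\hbar}}{S(t+i\eta)S(t-i\eta)}.\tag{18}$$
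By (13) and Proposition 3,
$$\Theta=\frac{t(t-\ell)}{2\hbar}-\frac{\pi^2}{3\hbar}-\frac\hbar{12}-\frac\pi2+\partial_tF^{NS}+\sum_w\frac{\cot\vartheta_w}w\tilde Q_1^w.\tag{19}$$
In particular $|\omega_{\sigma n}|\le(C\tilde Q_2)^{n+1/2}$.

We will use (17) in the form
$$\psi_+=\theta\psi_-+\chi,\qquad\theta(x)=\omega_\alpha\frac\pi\hbar\coth\frac{\pi(x-x_\alpha)}\hbar.\tag{20}$$
Here $\chi$ solves (15) and is regular along the string of $x_\alpha$.

## 5. The resolvent and its trace

The operator $\mathsf O+\kappa$ is unitarily equivalent to
$$Hf=\Lambda\big(f(x+i\hbar)+f(x-i\hbar)\big)+(2\cosh x+\kappa)f.$$
Let $\varphi(x)=2\pi/(\hbar\langle x\rangle)$. It is odd and $i\hbar$-antiperiodic, with residue $1$ at $0$.

Index vectors by $I\sqcup\bar I$, two copies of $I$. Let $\Omega$ be diagonal with entry $\omega_\alpha$ at both $\alpha$ and $\bar\alpha$. Let $M_{\alpha\bar\beta}=M_{\bar\beta\alpha}=\varphi(x_\alpha+x_\beta)$, with all other entries zero. Define
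$$\tau=\det(1-\Omega M),\qquad B=\Omega+\Omega M\Omega+\Omega M\Omega M\Omega+\cdots.$$
The entries of $M$ grow polynomially, so both converge absolutely and $\tau\neq0$. The matrix $B$ is symmetric, and for the basis vector $\delta_\alpha$,
$$B(\delta_\alpha-\omega_\alpha M\delta_\alpha)=\omega_\alpha\delta_\alpha.\tag{21}$$

Let $v_-(x)$ have entries $\varphi(x-x_\alpha)$ on $I$, and let $v_+(x)$ have entries $-\varphi(x+x_\alpha)$ on $\bar I$. Their other entries are zero. Note that $v_+(x_\alpha)=-M\delta_\alpha$. Put $u=\psi_-v_-+\psi_+v_+$ and
$$\mathcal G(x,y)=\varphi(x-y)\big(\psi_+(x)\psi_-(y)-\psi_-(x)\psi_+(y)\big)+u(x)^TBu(y).$$
The first term has the form of the resolvent in [FT]. The second is the modification.

**Proposition 4.** *The kernel of $H^{-1}$ is $\mathcal G/2\pi i$.*

*Proof.* Fix a real $y\ne\pm a$. At $p=x_\alpha+ij\hbar$, (17) gives
$$\operatorname{Res}_pu=(-1)^j\psi_-(p)(\delta_\alpha-\omega_\alpha M\delta_\alpha).$$
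By (21), the second term of $\mathcal G(\cdot,y)$ has residue $(-1)^j\omega_\alpha\psi_-(p)\psi_-(y)\varphi(y-x_\alpha)$. This cancels the residue of the first term. The same holds on $-\Pi$, since $\mathcal G(-x,-y)=\mathcal G(x,y)$.

So $\mathcal G(\cdot,y)$ is meromorphic, with poles only at $y+ij\hbar$, $j\ne0$. By (15) it is annihilated pointwise by $H$, and its residues at $y\pm i\hbar$ are $\pm1/\Lambda$. By (16) and the decay of $\varphi$, it lies in the form domain of $H$.

Entire functions $g$ with Gaussian decay in horizontal strips are a form core, as one sees by applying $e^{-\epsilon\mathsf x^2}e^{-\epsilon\mathsf p^2}$. For such $g$, shifting contours and collecting two half-residues gives
$$\int_{\mathbb R}(Hg)(x)\,\mathcal G(x,y)\,dx=2\pi i\,g(y).$$
Read as an identity for the form of $H$, this extends to the whole form domain. Taking $g=H^{-1}\phi$ proves the claim. ∎

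The kernel is continuous, so $\partial_\kappa\log\Xi=\operatorname{Tr}H^{-1}$ is its integral over the diagonal. There $\mathcal G(x,x)=R_0+u^TBu$, where $R_0=\psi_+'\psi_--\psi_+\psi_-'$. Define the integral along a contour passing below $\Pi$ and above $-\Pi$ by
$$\int_{\mathcal C}f=\int_{\mathbb R}f+2\pi i\sum_{p\in\Pi,\ \operatorname{Im}p<0}\big(\operatorname{Res}_pf-\operatorname{Res}_{-p}f\big).$$

**Proposition 5.** $\displaystyle\partial_\kappa\log\Xi=\partial_\kappa\log\tau+\frac1{2\pi i}\int_{\mathcal C}R_0.$

*Proof.* Let a dot denote $\partial_\kappa$ at fixed $m$, and let $\Delta f=f(x+i\hbar)-f(x)$. For any two solutions of (15), differentiating the equation gives
$$\Delta[\phi,\dot\chi]=\phi\chi.\tag{22}$$
Hence $u^TBu=\Delta\Phi$, where
$$\Phi=\sum_{\epsilon,\epsilon'=\pm}[\psi_\epsilon,\dot\psi_{\epsilon'}]\,v_\epsilon^TBv_{\epsilon'}.$$
By (16), $\Phi$ decays at both ends of the strip $0\le\operatorname{Im}x\le\hbar$. Also $\Phi(i\hbar-x)=-\Phi(x)$. Let $p_\alpha$ be the point of the string of $x_\alpha$ in this strip. Then
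$$\frac1{2\pi i}\int_{\mathbb R}u^TBu=-2\sum_{\alpha\in I}\operatorname{Res}_{p_\alpha}\Phi.$$

Insert (20), and put $\tilde v=v_-+\theta v_+$ and $D=[\psi_-,\dot\psi_-]$:
$$\Phi=D\,\tilde v^TB\tilde v+\big([\chi,\dot\psi_-]+[\psi_-,\dot\chi]\big)\tilde v^TBv_++\big([\chi,\dot\chi]+\dot\theta\big)v_+^TBv_+.$$
The residue of $\tilde v$ at $p_\alpha$ is $\pm(\delta_\alpha-\omega_\alpha M\delta_\alpha)$, and its $\alpha$ entry has no constant term. By (21), both $\tilde v^TBv_+$ and $\tilde v^TB\tilde v-\omega_\alpha(x-p_\alpha)^{-2}$ are regular there. Let $M'$ be $M$ with $\varphi'$ in place of $\varphi$. Using (21) once more,
$$\operatorname{Res}_{p_\alpha}\Phi=\omega_\alpha D'(p_\alpha)+\dot\omega_\alpha(MBM)_{\alpha\alpha}+2\dot x_\alpha(BM')_{\alpha\alpha}.$$
Since $-\partial_\kappa\log\tau=\operatorname{tr}(\dot\Omega MBM+B\dot M)$, the last two terms sum over $I$ to $-\frac12\partial_\kappa\log\tau$.

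By (20), the singular part of $R_0$ along the string is that of $\theta'\psi_-^2$. So (22) gives $\operatorname{Res}_pR_0=-\omega_\alpha(\Delta D)'(p)$. By (14), $D'(p_\alpha-ij\hbar)\to0$ geometrically as $j\to+\infty$. The residues therefore telescope:
$$\sum_{j\ge1}\operatorname{Res}_{p_\alpha-ij\hbar}R_0=-\omega_\alpha D'(p_\alpha).$$
Since $R_0$ is even, these are exactly the correction terms in $\int_{\mathcal C}R_0$. ∎

## 6. The remaining integral

Let $J_0(t)=J-\log Z(\tilde q,\tilde q^{-1};\tilde Q_1,\tilde m)$. This is (3) with its last term replaced by $-\sum_w\tilde Q_1^w/(2w\sin^2\vartheta_w)$. Since $\partial_t(\mathcal E-1)=\mathcal E\partial_t$ and $\mathcal E\tilde Q_1=0$, (19) gives
$$\partial_tJ_0=\mathcal E\Theta/2\pi.\tag{23}$$

**Proposition 6.** $\displaystyle\frac1{2\pi i}\int_{\mathcal C}R_0=\partial_\kappa J_0.$

*Proof.* With $\nu_\pm=\nu(e^{\pm x})$,
$$c_0P\,R_0=\nu_+'\nu_--\nu_+\nu_-'+\nu_+\nu_-(\log P\gamma^2)'.$$
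The residue of $R_0$ at a point $x_{\sigma n}-ij\hbar$ below the real axis is $r_{\sigma j}$ times a quantity polynomially bounded in $j$. There are $O(j)$ such values of $n$. So at fixed $a$, the integral $\int_{\mathcal C}R_0$ may be expanded termwise in $m$, with coefficients linear in $\ell$.

We therefore argue coefficientwise. Each coefficient is meromorphic, and $\mathcal C$ becomes an ordinary contour. The identities of §§3–4 hold coefficientwise for variable $\hbar$, so $\mathcal E$ may be applied to them.

Put $g=\psi_+\psi_-=\nu_+\nu_-/(c_0P)$ and $L=\log(\psi_+/\psi_-)$, so that $R_0=gL'$. Define
$$\hat{\mathcal E}=\mathcal E+(x-i\pi)\partial_x,\qquad f=g\,\hat{\mathcal E}L=\psi_-\hat{\mathcal E}\psi_+-\psi_+\hat{\mathcal E}\psi_-.$$
By (14), $L(x+2\pi i)-L(x)$ depends only on $\ell/\hbar$ and $(x+i\pi\pm a)/\hbar$. It is therefore killed by $\mathcal E+(x+i\pi)\partial_x$. Since $g$ is $2\pi i$-periodic,
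$$f(x+2\pi i)-f(x)=2\pi i\,R_0(x).\tag{24}$$

For $\alpha=(\sigma,0)$, (18) gives $\hat{\mathcal E}\theta=i\sigma(\mathcal E\Theta)\theta$. So by (20), $f-i\sigma(\mathcal E\Theta)g$ is regular along that string. In particular, each coefficient of $f$ has finitely many poles on it. Only these two strings lie between $\mathcal C$ and $\mathcal C+2\pi i$, and $f$ decays exponentially. Thus (24) gives
$$\int_{\mathcal C}R_0=-i\,\mathcal E\Theta\sum_\sigma\sigma\sum_j\operatorname{Res}_{x_{\sigma0}+ij\hbar}\,g.$$

By (14) and (15), $[\psi_-,\dot\psi_+]+\dot\gamma/\gamma$ is coefficientwise rational in $e^x$. By (22), $g$ therefore equals $(\dot P/P)(x+i\hbar)$ plus $\Delta$ of a rational function of $e^x$. The residues of the latter telescope along a string, so the inner sum is $-\sigma\dot a$. Hence $\int_{\mathcal C}R_0=i\,\dot t\,\mathcal E\Theta$, and (23) finishes the proof. ∎

## 7. The τ-function is the Nekrasov sum

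The expansion in minors below follows [GL, G]. We give it in full because its phases matter.

**Proposition 7.** $e^{J_0}\tau=\Sigma(\mu)$.

*Proof.* Expanding in principal minors gives the absolutely convergent sum
$$\tau=\sum_{r\ge0}\ \sum_{\substack{X,X'\subset I\\|X|=|X'|=r}}(-1)^r\prod_{\alpha\in X\sqcup X'}\omega_\alpha\ \Big(\det_{\alpha\in X,\beta\in X'}\varphi(x_\alpha+x_\beta)\Big)^2.\tag{25}$$
Regard the points $x_\alpha$, $\alpha\in X$, as particles and the points $-x_\beta$, $\beta\in X'$, as holes on the two lattices $\pm a+2\pi i(\mathbb Z+\frac12)$. By the Maya diagram bijection, $(X,X')$ corresponds to partitions $\lambda_\pm$ with charges $\pm N$. Writing $|\lambda|=|\lambda_+|+|\lambda_-|$,
$$\sum_{X\sqcup X'}\sigma=2N,\qquad\sum_{X\sqcup X'}(n+\tfrac12)=|\lambda|+N^2.$$

Work in the group ring with symbols $[y]$ and involution $\overline{[y]}=[-y]$. Set $\mathsf E(\sum n_i[y_i])=\prod\langle y_i\rangle^{n_i}$ and
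$$\mathsf q=[2\pi i],\quad\delta=\mathsf q^{1/2}-\mathsf q^{-1/2},\quad W_N=[a]\mathsf q^N+[-a]\mathsf q^{-N},\quad\mathsf S=\sum_X[x_\alpha]-\sum_{X'}[-x_\beta].$$
Let $V=\sum_\sigma\sum_{\square\in\lambda_\sigma}[\sigma a]\mathsf q^{\sigma N+\text{content}(\square)}$. Adding boxes one at a time shows that $W_0+\delta\mathsf S=W_N+\delta^2V$.

The tangent character of $(\lambda_+,\lambda_-)$ is $\mathcal T=W_N(V+\bar V)+\delta^2V\bar V$. Its term in $Z(\tilde q,\tilde q^{-1})$, evaluated at $t+4\pi iN$, is $\tilde m^{|\lambda|}\mathsf E(-\mathcal T)$. Eliminating $V$,
$$-\mathcal T=\mathsf S\bar{\mathsf S}-\frac{(\mathsf S-\bar{\mathsf S})W_0}\delta+\frac{W_N^2-W_0^2}{\delta^2}.$$
For $\alpha=(\sigma,n)$,
$$\frac{([x_\alpha]-[-x_\alpha])W_0}\delta=1+\mathsf D_\alpha+\sigma\frac{[t]-[-t]}{\mathsf q-1},$$
$$\mathsf D_\alpha=[\sigma t]+\sum_{l=1}^n\big(\mathsf q^l+\mathsf q^{-l}+[\sigma t]\mathsf q^l+[-\sigma t]\mathsf q^{-l}\big).$$

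Now $\mathsf E(\mathsf D_\alpha)$ is the product of brackets in the denominator of (18). By Cauchy's determinant, $\mathsf E(\mathsf S\bar{\mathsf S}-2r)=(-1)^r\det(1/\langle x_\alpha+x_\beta\rangle)^2$. So the term of (25) is the Nekrasov term multiplied by
$$c_N=\tilde m^{N^2}e^{2iN\Theta}\,\mathsf E\Big(2N\frac{[t]-[-t]}{\mathsf q-1}-\frac{W_N^2-W_0^2}{\delta^2}\Big).$$

Using $\langle-y\rangle=-\langle y\rangle$, the last factor is $(-1)^N\mathsf E(-[t]\,\mathsf u(\mathsf q))$, where
$$\mathsf u=\frac{2(\mathsf q^{2N}-1)-2N(\mathsf q-\mathsf q^{-1})}{\delta^2},\qquad\mathsf u(1)=4N^2,\qquad\mathsf u'(1)=\frac{8N^3-2N}3.$$
Since $\langle t+2\pi il\rangle=e^{\pi(t+2\pi il)/\hbar}(1-\tilde Q_1\tilde q^{-l})$,
$$\log\mathsf E(-[t]\mathsf u)=-\frac{4\pi N^2t}\hbar-\frac{4\pi^2i(4N^3-N)}{3\hbar}-\sum_w\frac{\tilde Q_1^w}w\Big(\frac{\tilde q^{-2Nw}-1}{2\sin^2\vartheta_w}+2iN\cot\vartheta_w\Big).$$
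On inserting (19), the sign $(-1)^N$ and the cotangents cancel:
$$\begin{aligned}\log c_N={}&iN\Big(\frac{t(t-\ell)}\hbar+\frac{2\pi^2}{3\hbar}-\frac\hbar6\Big)-\frac{2\pi N^2(2t-\ell)}\hbar-\frac{16\pi^2iN^3}{3\hbar}\\&+2iN\partial_tF^{NS}-\sum_w\frac{\tilde Q_1^w(\tilde q^{-2Nw}-1)}{2w\sin^2\vartheta_w}.\end{aligned}$$
This equals $J_0(t+4\pi iN)-J_0(t)$. Summing over the partitions and over $N$ proves the proposition. ∎

## 8. End of the proof and consequences

For Diophantine $\hbar/\pi$, Propositions 5–7 show that $\Xi(e^\mu)/\Sigma(\mu)$ is constant for large real $\mu$. By analytic continuation,
$$\Xi(e^\mu)\Sigma(\mu')=\Xi(e^{\mu'})\Sigma(\mu)\tag{26}$$
throughout the half-plane of §2. That half-plane can be chosen locally uniformly in $\hbar$.

After rescaling, $\mathsf O=2\cosh(\sqrt\hbar\,\mathsf x)+2\Lambda\cosh(\sqrt\hbar\,\mathsf p)$ with $[\mathsf x,\mathsf p]=i$. These forms increase with $\hbar$ and share the core used in §5. By monotone convergence of forms, the eigenvalues are continuous and increasing in $\hbar$, so $\Xi$ is continuous in $\hbar$. The sum $\Sigma$ is continuous by §2.

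Diophantine values are dense, so (26) holds for every $\hbar>0$. Neither $\Xi$ nor $\Sigma$ vanishes identically, and the Theorem follows. ∎

**Corollary 8.** *Write $\Xi=\sum_n Z_n\kappa^n$. For $\mu_1>\mu_0$,*
$$Z_n=\frac{e^A}{2\pi i}\int_{\mu_1-i\infty}^{\mu_1+i\infty}e^{J(\mu)-n\mu}\,d\mu.$$
*For $E>\mu_0$, the number $e^E$ is an eigenvalue of $\mathsf O$ exactly when $\Sigma(E+i\pi)=0$.*

Both statements follow from (4), the first by Cauchy's formula. The case $n=0$ determines $A$. Thus $J$ determines $\Xi$, and with it the whole spectrum.

**Corollary 9.** *Formula (4) continues to $|\operatorname{Im}\ell|<\hbar+2\pi$. In particular, it holds for the grand partition function of the ABJM matrix model at every level $k>0$.*

*Proof.* Put $\hbar=\pi b^2$, and let $\Phi_b$ be Faddeev's quantum dilogarithm. By [KMZ, §2.1], $\Xi$ is the Fredholm determinant of the kernel
$$m^{-1/4}\,\frac{v(x-\ell/4\pi b)\,v(x+\ell/4\pi b)}{2b\cosh(\pi(x-y)/b)},\qquad v(x)=e^{\pi bx/2}\frac{\Phi_b(x+ib/4)}{\Phi_b(x-ib/4)}.$$
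The function $v$ is holomorphic and decays exponentially in $|\operatorname{Im}x|<b/4+1/(2b)$. So $\Xi$ is holomorphic in the stated strip, and (26) persists there. At $b^2=k$ and $\ell=i\hbar$, the numerator equals $1/(2\cosh\pi bx)$. This is the ABJM kernel of [MP], with fugacity $m^{-1/4}\kappa$. ∎
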